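\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sy}{\mathbb S^d}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\Sup}{\mathcal S}
\newcommand{\Cs}{\mathcal C}
\newcommand{\Ks}{\mathcal K}
\newcommand{\Rs}{\mathcal R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\osc}{\operatorname*{osc}}

\title[Homogenization with little or no ellipticity]{Stochastic homogenization of fully nonlinear equations with little or no ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

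\begin{abstract}
We prove stochastic homogenization for degenerate elliptic, fully nonlinear equations in nondivergence form. No convexity is assumed, and the diffusion matrices may have rank one: only their trace is bounded from below. The first result concerns a stationary-ergodic equation which is elliptic on a Poisson cloud of balls, however small and sparse, and may degenerate everywhere else. We show that it homogenizes to a uniformly elliptic equation and obeys a H\"older estimate on large scales. This is false for a periodic array of balls, and the proof rests on a nucleation argument like the one in bootstrap percolation. The second result requires no ellipticity anywhere. If the equation is a local function of independent variables and lies at bounded distance from a deterministic one, then it homogenizes, and the approximate correctors converge at an algebraic rate whose exponent depends only on the dimension. This covers equations for a single eigenvalue of the Hessian and degenerate Hessian equations, and it extends to nonlinear curvature flows with random mobility and forcing.
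\end{abstract}

\maketitle

\section{Introduction}

We prove homogenization results for random equations of the form
\begin{equation}\label{pde}
F\Bigl(D^2u^\varepsilon,\frac x\varepsilon,\omega\Bigr)=0\qquad\text{in }U\subseteq\R^d,\quad d\ge2,
\end{equation}
whose ellipticity vanishes on most of the space, or on all of it. In terms of the underlying stochastic game, the one thing we ask at every point is that the diffusion cannot be brought to rest. It may be confined at each instant to a single direction, chosen by the medium or by either player.

A typical example is the Isaacs equation
\begin{equation}\label{ex1}
\inf_\alpha\sup_\beta\Bigl\{-\tr\Bigl((\sigma_{\alpha\beta}\sigma_{\alpha\beta}^t)\Bigl(\frac x\varepsilon\Bigr)D^2u^\varepsilon\Bigr)-f_{\alpha\beta}\Bigl(\frac x\varepsilon\Bigr)\Bigr\}-a\Bigl(\frac x\varepsilon\Bigr)^2\Delta u^\varepsilon=0 ,
\end{equation}
with bounded, Lipschitz, stationary-ergodic coefficients and $\tr(\sigma_{\alpha\beta}\sigma_{\alpha\beta}^t)\ge1$. If $a$ is bounded away from zero, then \eqref{ex1} homogenizes by the theorem of Caffarelli, Souganidis and Wang \cite{CSW}. Armstrong and Smart \cite{AS1} showed that it suffices for the local ellipticity constant $\lambda$ to be positive with $\E[\lambda^{-d}]<\infty$, and that the effective equation is then still uniformly elliptic. We reach the same conclusions when $a=1$ on the balls of some radius about the points of a Poisson process, with no condition elsewhere. The radius and the intensity are arbitrary. The elliptic region may therefore consist of isolated islands which fill as small a fraction of space as we please.

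One would expect a player simply to steer around such islands. If they are small and periodically arranged this is possible, and homogenization fails. For a Poisson cloud it is impossible, for a reason which is invisible on moderate scales. A closed set to which a moving martingale can be confined has no local extreme points. Somewhere the islands happen to cover a very large ball. We prove that a set without local extreme points which avoids this ball, and the islands touching it, must avoid a slightly larger ball, and so on without end. This is the critical droplet mechanism of bootstrap percolation, and our induction on the dimension is modeled on the arguments of van Enter \cite{vE} and Schonmann \cite{Sch} for that model. It yields a strong maximum principle and an Alexandroff--Bakelman--Pucci (ABP) inequality, with which we can run the obstacle method of \cite{CSW,AS1}.

Our second example has no elliptic region at all:
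\begin{equation}\label{ex2}
-\lambda_k\Bigl(D^2u^\varepsilon+B\Bigl(\frac x\varepsilon\Bigr)\Bigr)=f\Bigl(\frac x\varepsilon\Bigr),
\end{equation}
where $\lambda_k$ is the $k$th eigenvalue. For $1<k<d$ this operator is neither convex nor concave. When $B$ and $f$ vanish, every continuous function of one variable is a solution, so there is no interior regularity on any scale. We show that equations like \eqref{ex2} nevertheless homogenize if the medium is a local function of independent variables. As in the work of Armstrong and Cardaliaguet \cite{AC} on Hamilton--Jacobi equations, a concentration estimate takes the place of subadditivity. The difficulty is to sum the influences of the individual variables, since each one is governed by a different linearization of the equation. We add a sparse auxiliary noise to the right-hand side, in the spirit of sprinkling in percolation theory. It barely changes the solution, and it allows us to bound all the influences by the partial derivatives of one function at one point.

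We now state the hypotheses and the results.

\subsection*{The model}
Fix $\Lambda,K\ge1$. For $N$ in the space $\Sy$ of symmetric matrices, set
\[
\M_0(N):=\max_{0\le A\le\Lambda I,\ \tr A\ge1}\bigl(-\tr(AN)\bigr),\qquad
\M_1(N):=\max_{I\le A\le\Lambda I}\bigl(-\tr(AN)\bigr).
\]
Thus $\M_1\le \M_0$, and $\M_1$ is a Pucci operator. We consider a random continuous function $F:\Sy\times\R^d\to\R$, usually omitting $\omega$ from the notation, and we always assume the following.
\begin{itemize}
\item[(F1)] \emph{Stationarity and ergodicity}: the law of $F$ is invariant and ergodic under the translations of $\R^d$.
\item[(F2)] \emph{Degenerate ellipticity}: $|F(0,y)|\le K$ and $F(M,y)-F(N,y)\le\M_0(M-N)$.
\item[(F3)] \emph{The structure condition of} \cite{CIL}: there is a modulus $\varpi$ such that, for every $j>0$, we have $F(Y,z)-F(X,y)\le\varpi(j|y-z|^2+|y-z|)$ whenever
\begin{equation}\label{sums}
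-3j\begin{pmatrix}I&0\\0&I\end{pmatrix}\le\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\le3j\begin{pmatrix}I&-I\\-I&I\end{pmatrix}.
\end{equation}
\end{itemize}
Up to the value of $\Lambda$, the second part of (F2) says that $F$ is Lipschitz and nonincreasing in $M$, and that $F(M+tI,y)\le F(M,y)-t$ for $t\ge0$. To these we add one or the other of two conditions.
\begin{itemize}
\item[(F4)] \emph{Islands of ellipticity}: for some $\rho,\nu>0$, the operator can be coupled with a Poisson process $\Pi$ of intensity $\nu$ so that
\[
F(M,y)-F(N,y)\le\M_1(M-N)\qquad\text{for all }y\in\I:=\bigcup_{z\in\Pi}B_\rho(z).
\]
\item[(F5)] \emph{Bounded, local randomness}: $\omega=(\omega_z)_{z\in\Z^d}$ is distributed according to a product measure, $F(\cdot,y,\omega)$ depends only on the $\omega_z$ with $|z-y|\le K$, and for all values of the arguments
\[
|F(M,y,\omega)-F(M,y,\omega')|\le K,\qquad|F(M,y,\omega)-F(M,y',\omega)|\le K|y-y'|.
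\]
\end{itemize}

The coupling in (F4) need not be stationary, and $F$ need not be mixing. Suppose for instance that $F$ is a local function of i.i.d.\ variables on a randomly shifted lattice, and is uniformly elliptic wherever all nearby variables lie in some fixed set of positive probability. Then a multiple of $F$ satisfies (F4). Indeed, by \cite{LSS}, the set of sites within a fixed distance of $\Pi$ is dominated by a Bernoulli field of any prescribed positive density, once $\nu$ is small. This includes smoothed random checkerboards with one elliptic phase.

Condition (F5) holds for \eqref{ex2} if $B$ and $f$ are bounded, Lipschitz, local functions of a Poisson process or of white noise. It also covers admissible solutions of the Hessian equations $\sigma_k(D^2u+B)^{1/k}=f$, where $f\ge0$ may vanish. For these we take $F(M,y)$ to be the least $t$ such that $M+B(y)+tI$ lies in the closed G\r{a}rding cone and has $\sigma_k^{1/k}\ge f(y)$.

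\subsection*{The main results}
We consider the Dirichlet problem
\begin{equation}\label{bvp}
F\Bigl(D^2u^\varepsilon,\frac x\varepsilon\Bigr)=0\quad\text{in }U,\qquad u^\varepsilon=g\quad\text{on }\partial U,
\end{equation}
where $g\in C(\partial U)$ and $U$ is smooth, bounded and uniformly convex. Convexity ensures that the degenerate equation attains its boundary values, and \eqref{bvp} has a unique viscosity solution in $C(\overline U)$. We say that $F$ \emph{homogenizes to} a deterministic $\overline F:\Sy\to\R$ if $\overline F$ satisfies (F2) and, almost surely, for all such $U$ and $g$, the functions $u^\varepsilon$ converge uniformly as $\varepsilon\to0$ to the solution of
\[
\overline F(D^2u)=0\quad\text{in }U,\qquad u=g\quad\text{on }\partial U .
\]

\begin{teo}\label{T1}
Assume \textup{(F1)--(F4)}. There are $\lambda_0,\gamma,C>0$, depending only on $d,\Lambda,\rho$ and $\nu$, such that the following hold.
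\begin{itemize}
\item[(i)] $F$ homogenizes to a uniformly elliptic operator $\overline F$:
\[
\lambda_0\tr N\le\overline F(M)-\overline F(M+N)\le\Lambda\tr N\qquad\text{for all }N\ge0 .
\]
\item[(ii)] There is an almost surely finite $R_0$ with this property. If $R_0\le r\le R$ and $u$ is the difference of two continuous solutions of $|F(D^2\,\cdot\,,y)|\le k$ in $B_R$, then
\[
\osc_{B_r}u\le C\Bigl(\frac rR\Bigr)^\gamma\Bigl(\osc_{B_R}u+kR^2\Bigr).
\]
\end{itemize}
\end{teo}

To state the second result, for $M\in\Sy$ and $R\ge2$ we let $v_R$ be the bounded solution of the approximate cell problem
\begin{equation}\label{cell}
R^{-2}v_R+F(M+D^2v_R,y)=0\qquad\text{in }\R^d .
\end{equation}

\begin{teo}\label{T2}
Assume \textup{(F1)--(F3)} and \textup{(F5)}. Then $F$ homogenizes to an operator $\overline F$. Moreover, there is $C$, depending only on $d,\Lambda,K$ and a bound for $|M|$, such that for all $R\ge2$ and $t\ge0$,
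\begin{equation}\label{rate}
\PP\Bigl[\,\sup_{B_{R^9}}\bigl|R^{-2}v_R+\overline F(M)\bigr|>C(t+\log R)R^{-1/(d+2)}\Bigr]\le e^{-t}.
\end{equation}
\end{teo}

The rate allows us to treat dependence on the gradient, including the singular dependence of level-set equations. Consider
\begin{equation}\label{par}
m\Bigl(\frac x\varepsilon\Bigr)u^\varepsilon_t+F\Bigl(D^2u^\varepsilon,Du^\varepsilon,\frac x\varepsilon\Bigr)=0\quad\text{in }\R^d\times(0,T),\qquad u^\varepsilon(\cdot,0)=u_0 .
\end{equation}
The gradient ranges over $\mathcal P=\R^d$ or $\mathcal P=\R^d\setminus\{0\}$. In the second case we require $|F(0,p,y)|\le K|p|$ for $0<|p|\le1$, and solutions are defined by means of the semicontinuous envelopes of $F$.

\begin{teo}\label{T3}
Let $(m,F)$ be stationary and a local function of independent variables, as in \textup{(F5)}, with $1\le m\le\Lambda$ and $|Dm|\le K$. Suppose that $F(\cdot,p,\cdot)$ satisfies \textup{(F2)} and \textup{(F5)} and that
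\[
|F(M,p,y)-F(M,p',y)|\le K(1+|M|)|p-p'|,
\]
where $K$ may depend on a compact subset of $\mathcal P$ containing $p$ and $p'$. Then there is a continuous, degenerate elliptic $\overline H:\Sy\times\mathcal P\to\R$ such that the following holds almost surely. For every bounded, uniformly continuous $u_0$, any bounded solutions $u^\varepsilon$ of \eqref{par} converge locally uniformly to the unique bounded solution of $u_t+\overline H(D^2u,Du)=0$ with $u(\cdot,0)=u_0$.
\end{teo}

This applies, for example, to hypersurfaces whose normal velocity $V$ obeys
\[
m(x/\varepsilon)V=\kappa_{i_1}+\dots+\kappa_{i_k}+c(x/\varepsilon),
\]
for any nonempty selection of the ordered principal curvatures and a forcing $c$ which may change sign.

Theorem \ref{T1} does not contain the theorem of \cite{AS1}, which allows the trace to degenerate and needs no Poisson process. We do not claim that the exponent in \eqref{rate} is optimal. We also do not know whether every local function of a Poisson process which satisfies (F1)--(F3) homogenizes.

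\subsection*{A brief literature review}
For uniformly elliptic equations in nondivergence form, stochastic homogenization goes back to Papanicolaou and Varadhan \cite{PV} in the linear case and to \cite{CSW} in the nonlinear case. An algebraic rate, with an exponent depending on the ellipticity, was obtained in \cite{AS2}. Armstrong and Lin \cite{AL} proved optimal corrector estimates for linear equations by concentration methods. Following \cite{AS1}, strictly elliptic equations under integrability conditions on the ellipticity have been studied by Bowman \cite{B}, who proves Harnack inequalities, and by Huang and Ma \cite{HM}, who prove quantitative homogenization.

The closest precedents of Theorem \ref{T1} are linear and discrete. Guo and Zeitouni \cite{GZ} proved an invariance principle for elliptic balanced random walks in i.i.d.\ environments. Berger and Deuschel \cite{BD} removed the ellipticity, and Berger, Cohen, Deuschel and Guo \cite{BCDG} proved a large-scale Harnack inequality for the same walks. The idea of an ABP inequality at a random scale is taken from these works. Their walk, however, cannot look ahead, whereas a controlled diffusion can be steered with knowledge of the whole environment.

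Degenerate nonlinear equations in periodic and almost periodic media were considered by Lions and Souganidis \cite{LS}, and curvature flows in periodic media, in the scaling of \eqref{par}, by Morfe \cite{Mo}. The geometric motions in \cite{AC} are random, but are driven by a coercive first-order term and have a first-order limit. We know of no earlier stochastic homogenization theorem, with a second-order limit, for nonconvex equations which are not strictly elliptic.

\subsection*{Outline of the paper}
Section \ref{PO} collects preliminary facts. In Section \ref{EO} we carry out the nucleation argument and derive the maximum principles. Theorem \ref{T1} is proved in Section \ref{HO}. Section \ref{NO}, which is independent of the two before it, contains the proofs of Theorems \ref{T2} and \ref{T3}. In Section \ref{CE} we discuss the need for the hypotheses.

\section{Preliminaries}\label{PO}

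\subsection*{Notation}
The letters $C$ and $c$ stand for positive deterministic constants. We write $Q_L(x):=x+(-L,L)^d$, $Q_L:=Q_L(0)$ and $|p|_1:=\sum_i|p_i|$. A family of sets $E_R$ is \emph{negligible} if $|E_R+B_1|=o(R^d)$ as $R\to\infty$. Probability spaces are taken to be complete. Events which we define by quantifying over closed sets or continuous functions are then measurable, because projections of Borel sets are. The ergodic theorem always means Wiener's theorem on the almost sure convergence of averages of an integrable stationary field over large balls of $\R^d$ or $\Z^d$.

\subsection*{Supersolutions}
Let $\M(N,y):=\M_1(N)$ for $y\in\I$ and $\M(N,y):=\M_0(N)$ otherwise, with $\I:=\varnothing$ when (F4) is not assumed. Since $\I$ is open, $\M$ is upper semicontinuous. For $f\ge0$ we write $u\in\Sup(f)$ if $u$ is lower semicontinuous and $\M(D^2\varphi(y),y)\ge-f(y)$ whenever a smooth $\varphi$ touches $u$ from below at $y$.

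For constant $k$, the class $\Sup(k)$ is preserved by minima, by lower half-relaxed limits and by adding affine functions. Adding $\frac s2|y|^2$, with $s\ge0$, maps it to $\Sup(k+d\Lambda s)$. The defining condition is automatic at a maximum point of $u$. If $u\in\Sup(k)$ and $k'>k$, then $u-\frac{k'}2|y|^2$ has no local minimum. Hence, if $u\in\Sup(k)$ in an open set $O\subseteq B_r$ and is lower semicontinuous on $\overline O$, then
\begin{equation}\label{minp}
\min_{\overline O}u\ge\min_{\partial O}u-\tfrac12kr^2 .
\end{equation}

\begin{lem}\label{diff}
If $F(D^2u,y)\ge a$ and $F(D^2v,y)\le b$ for constants $a\le b$, then $u-v\in\Sup(b-a)$.
\end{lem}

\begin{proof}
Let $\varphi$ touch $u-v$ strictly from below at $y_0$, and maximize $v(y)-u(z)+\varphi(z)-\frac j2|y-z|^2$ near $(y_0,y_0)$. As $j\to\infty$ the maximum points tend to $(y_0,y_0)$ and $j|y-z|^2\to0$. The theorem on sums \cite[Theorem 3.2]{CIL} provides $X,Y$ satisfying \eqref{sums} with $F(X,y)\le b$ and $F(Y+D^2\varphi(z),z)\ge a$. Thus
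\[
a-b\le\M(D^2\varphi(z),z)+F(Y,z)-F(X,y),
\]
and we pass to the limit using (F3).
\end{proof}

Together with \eqref{minp}, this gives the comparison principle. Let $n$ be the inner normal to $U$ at $x_0\in\partial U$. For $\eta>0$ and $T$ large, the functions
\begin{equation}\label{barrier}
g(x_0)\pm\bigl(\eta+Tn\cdot(x-x_0)-\tfrac K2|x-x_0|^2\bigr)
\end{equation}
are barriers for \eqref{bvp} which do not depend on $\varepsilon$. So \eqref{bvp} is well posed, by Perron's method.

\subsection*{Approximate correctors}
We use Evans' perturbed test function method \cite{Ev} in the following form.

\begin{lem}\label{ptf}
Let $\overline F$ satisfy \textup{(F2)}. Suppose that for each $M$, almost surely, there are continuous functions $\phi^\varepsilon$ such that $\phi^\varepsilon\to0$ and $|F(M+D^2\phi^\varepsilon,x/\varepsilon)-\overline F(M)|\le o(1)$, uniformly on any given ball. Then $F$ homogenizes to $\overline F$. Moreover, almost surely, lower half-relaxed limits of uniformly bounded supersolutions of $F(D^2u^\varepsilon,x/\varepsilon)\ge a$ satisfy $\overline F(D^2u)\ge a$, and likewise for subsolutions.
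\end{lem}

\begin{proof}
We work on the event that the hypothesis holds for all rational $M$. If the lower limit $u$ is not a supersolution, then $u-q$ has a strict local minimum at some $x_0$, for a quadratic $q$ with rational Hessian $M$ and $\overline F(M)<a$. For small $\varepsilon$, the function $q+\phi^\varepsilon$ is a subsolution of $F\le a$. So $u^\varepsilon-q-\phi^\varepsilon$ attains its minimum over a small closed ball about $x_0$ on the boundary. In the limit this contradicts strictness. Subsolutions are treated in the same way. By \eqref{barrier}, both half-relaxed limits of the solutions of \eqref{bvp} equal $g$ on $\partial U$, and they coincide by comparison for $\overline F$.
\end{proof}

\subsection*{The Peierls estimate}
Suppose that each closed cube $\overline Q_L(x)$, $x\in2L\Z^d$, is good or bad, and that the states of families of cubes at distance at least $nL$ from one another are independent. There is $p_0(n,d)>0$ such that, if each cube is bad with probability at most $p_0$, then the components of the union of the bad cubes which meet a given bounded set have diameters with exponential tails. This follows by counting paths, since a path of $j$ distinct cubes contains $cj$ independent ones. Note that a point lying in no good cube is in the interior $O$ of such a component, and that $\partial O$ is covered by good cubes.

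\section{Maximum principles in a Poisson cloud}\label{EO}

This section involves only the process $\Pi$ and the class $\Sup$. After a dilation, we may suppose that $\rho=4$. We set $\beta:=21d$.

\subsection*{Webs}
A relatively closed subset $Z$ of an open set $V$ is a \emph{web} in $V$ if no quadratic polynomial with positive definite Hessian has a local maximum relative to $Z$. It is enough to exclude strict local maxima. A web is \emph{saturated} if it contains every ball $B_\rho(z)\subseteq V$, $z\in\Pi$, which it meets. We will see that the zero set of a nonnegative function in $\Sup(0)$ is a saturated web.

\begin{lem}\label{webs}
\textup{(a)} If $Z$ is a web in $V$, the set $O\Subset V$ is open and $a$ is affine, then $\sup_{Z\cap\overline O}a=\sup_{Z\cap\partial O}a$.

\textup{(b)} Every sequence of webs in $V$ has a subsequence which converges, in the sense of Kuratowski, to a web in $V$.

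\textup{(c)} If $Z\subseteq\{y_d\ge0\}$ is a web in $V'\times(-1,1)$, then $\{y':(y',0)\in Z\}$ is a web in $V'\subseteq\R^{d-1}$.
\end{lem}

\begin{proof}
For (a), maximize $a+\eta|y|^2$ over $Z\cap\overline O$ and let $\eta\to0$. For (b), closed sets are sequentially compact for this convergence. If $q$ has a strict local maximum on the limit set, then it has local maxima nearby on the approximating sets. For (c), suppose that $q(y')$ has a strict local maximum on the slice at $y_0'$. The maximum points of $q(y')+y_d^2-Ty_d$, on the part of $Z$ in a small closed ball about $(y_0',0)$, tend to the center as $T\to\infty$. They are thus eventually local maxima on $Z$.
\end{proof}

Given $r_0\ge10$, we call $x$ a \emph{seed} if $B_{r_0}(x)\subseteq\I$ and, for every $r\ge r_0$, each saturated web in $B_{4r}(x)$ which does not contain $x$ is disjoint from $B_r(x)$. The following is the heart of Theorem \ref{T1}.

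\begin{prop}[Nucleation]\label{seed}
If $r_0$ is large enough, then the origin is a seed with positive probability. Consequently, the probability that $Q_{L/2}$ contains a seed tends to $1$ as $L\to\infty$.
\end{prop}

\begin{proof}
The second assertion follows from the first by the ergodicity of $\Pi$ under $\Z^d$. It implies:
\begin{itemize}
\item[$(A_d)$] With probability tending to $1$ as $L\to\infty$, every web in $Q_{\beta L}$ which is disjoint from $\I$ is disjoint from $\overline Q_L$.
\end{itemize}
Indeed, such a web is saturated and contains no seed, and we may take $r=5\sqrt dL$. By dilation, $(A_d)$ then holds for every radius and intensity. The statement $(A_1)$ is true because a web in an interval is either empty or the whole interval. So it suffices to deduce the first assertion in dimension $d$ from $(A_{d-1})$. We write $y=(y',y_d)$ and use primes for sets in $\R^{d-1}$.

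\emph{Step 1: A flat face advances.} Project the points $z\in\Pi$ with $|z_d|<1$ to $\R^{d-1}$. This gives a Poisson process; let $\I'$ be the union of the unit balls about its points. Note that $B_1'(z')\times(-1,1)\subseteq B_4(z)$ for each such $z$. Call a web in $V'\times(-1,1)$ \emph{admissible} if it lies in $\{y_d\ge0\}$ and is disjoint from $\I'\times(-1,1)$. We claim that there is $h\in(0,\frac12)$ such that, with probability at least $1-Ce^{-cm}$,
\begin{equation}\label{face}
\text{every admissible web in }B_m'\times(-1,1)\text{ is disjoint from }B_1'\times(-1,h).
\end{equation}

For $x\in2L\Z^{d-1}$, declare $\overline Q{}'_L(x)$ good if every admissible web in $Q'_{\beta L}(x)\times(-1,1)$ is disjoint from $\overline Q{}'_L(x)\times[0,h]$. If a cube is bad for every $h>0$, then Lemma \ref{webs}(b) and (c) produce a web in $Q'_{\beta L}(x)$ which avoids the open set $\I'$ and meets $\overline Q{}'_L(x)$. By $(A_{d-1})$, we can therefore make the probability of being bad as small as we wish, by choosing first $L$ and then $h$. The range of dependence is a fixed multiple of $L$, so the Peierls estimate applies. With probability at least $1-Ce^{-cm}$, all bad components meeting $B_1'$ lie in $B'_{m/2}$.

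Suppose that this is so, that $m$ is large, and that $y$ belongs to an admissible web in $B'_m\times(-1,1)$, with $y'\in B_1'$ and $y_d<h$. Then $y'$ is in no good cube, so it lies in the interior $O$ of a bad component. On the boundary of $O\times(-\frac12,\frac12)$, every point of the web has height at least $h$. This contradicts Lemma \ref{webs}(a) for the function $-y_d$, and proves \eqref{face}.

\emph{Step 2: A large ball grows.} Let $G_r$ be the event that every saturated web in $B_{2r}$ which is disjoint from $B_r$ is disjoint from $B_{r+h/2}$. We claim that, for large $r$,
\begin{equation}\label{grow}
\PP[G_r]\ge1-Cr^{d-1}\exp(-cr^{1/4}).
\end{equation}
Let $Z$ be such a web and $e$ a unit vector. Use orthonormal coordinates with origin at $(r-h/4)e$ and last axis along $e$, and set $m:=r^{1/4}$. For large $r$ we have $(r-h/4)^2+(m+1)^2<r^2$, so the cylinder $B'_{m+1}\times(-1,0]$ lies in the original ball $B_r$. If $z\in\Pi$ has $|z_d|<1$ and $|z'|<m+1$, then $B_4(z)$ meets this cylinder. It is therefore not contained in $Z$, and by saturation it is disjoint from $Z$. Hence the part of $Z$ in $B'_m\times(-1,1)$ is admissible.

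The law of $\Pi$ is invariant under rigid motions, so Step 1 applies in these coordinates. Outside an event of probability $Ce^{-cm}$, which does not depend on $Z$, the web misses $B_1'\times(-1,h)$. The shell $B_{r+h/2}\setminus B_r$ is covered by $Cr^{d-1}$ such cylinders, and \eqref{grow} follows.

\emph{Step 3: A large ball nucleates.} Write $\Pi$ as the union of independent Poisson processes $\Pi_1$ and $\Pi_2$ of intensity $\nu/2$, and apply Steps 1 and 2 to $\Pi_1$. If $r_0$ is large, then with probability at least $\frac12$ the events $G_{r_0+jh/2}$, $j\ge0$, all occur for $\Pi_1$. Independently, with positive probability, the balls of $\Pi_2$ cover $B_{r_0}$. Suppose that both happen. Let $Z$ be a web in $B_{4r}$ which is saturated for $\Pi$, hence also for $\Pi_1$, with $0\notin Z$. Then $Z\cap B_{r_0}$ is open and closed in $B_{r_0}$, so it is empty. The events $G_{r_0+jh/2}$ now show, one after the other, that $Z$ misses $B_r$.
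\end{proof}

\subsection*{A quantitative strong maximum principle}
We say that $Q_L(x)$ is \emph{$\kappa$-linked} if the following holds for all $h\in\R$ and $k\ge0$. Whenever $u_1,u_2\in\Sup(k)$ are continuous and nonnegative in $Q_{\beta L}(x)$,
\begin{equation}\label{link}
u_1+u_2\ge2h\ \text{ in }Q_L(x)\qquad\text{implies that}\qquad\max_{i=1,2}\ \min_{\overline Q_{4L}(x)}u_i\ge\kappa h-k .
\end{equation}

\begin{lem}\label{linked}
Let $\eta>0$. For every sufficiently large $L$, there is $\kappa>0$ such that $Q_L$ is $\kappa$-linked with probability at least $1-\eta$.
\end{lem}

\begin{proof}
By Proposition \ref{seed}, it is enough to show that $Q_L$ is $\kappa$-linked for some $\kappa>0$ whenever $Q_{L/2}$ contains a seed $x$. Suppose that \eqref{link} fails for each $\kappa=1/n$. Then $h>0$, and we normalize $h=1$, so that $k$ and both minima are less than $1/n$. One of the two functions, call it $u^n$, is at least $1$ on half of $B_1(x)$. In $B_{r_0}(x)\subseteq\I$ it is a supersolution of a Pucci inequality. The weak Harnack inequality \cite[Theorem 4.8]{CC} gives $u^n\ge c$ in $B_1(x)$ for large $n$. The lower half-relaxed limit $u$ of $\min\{u^n,1\}$ is thus a nonnegative element of $\Sup(0)$, which is positive at $x$ and vanishes somewhere in $\overline Q_{4L}$.

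The set $Z:=\{u=0\}$ is a web. Indeed, suppose that $q$ is quadratic, $D^2q>0$, and $q$ has a strict local maximum on $Z$. Then $Tu-q$ has a local minimum nearby for large $T$, although $\M_0(D^2q)<0$. The web is saturated, by the strong maximum principle for $\M_1$ in each ball. It misses the seed $x$, so it misses $\overline Q_{4L}\subseteq B_{5\sqrt dL}(x)$. This is a contradiction.
\end{proof}

\subsection*{The ABP inequality}
The next lemma replaces the usual bound for the Hessian on the contact set.

\begin{lem}\label{slopes}
There is a $\Z^d$-stationary family $(\Rs_z)_{z\in\Z^d}$ of functions of $\Pi$, with exponential tails and $\Rs_z\ge d$, such that the following holds. Let $u\in\Sup(k)$ be continuous in $B_{\Rs_z}(z)$. Suppose that two affine functions, with slopes $p$ and $p'$, lie below $u$ in this ball and touch it at points of $z+[0,1]^d$. Then $|p-p'|\le Ck\Rs_z^2$.
\end{lem}

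\begin{proof}
We define $\Rs=\Rs_0$ and obtain the others by translation. For $x\in2L\Z^d$, declare $\overline Q_L(x)$ good if $Q_L(x+3L\sigma)$ is $\kappa$-linked for every $\sigma\in\{-1,1\}^d$. By Lemma \ref{linked}, we may fix $L\ge2$ and $\kappa$ so that the Peierls estimate applies. Consider the union of $[0,1]^d$ and the bad components meeting it. Let $\Rs$ be the least integer such that $B_\Rs$ contains $Q_{(\beta+4)L}(x)$ whenever the lattice cube $\overline Q_L(x)$ meets this union.

Let $y$ and $y'$ be the touching points. After subtracting the first affine function, we have $u\ge0$ and $u(y)=0$. The second becomes an affine function $a\le u$ with slope $p'-p$ and $a(y')\ge0$. Set $\hat a:=a+L|p-p'|_1$, so that $\hat a(y)\ge|p-p'|_1$.

Let $\xi$ belong to one of the above cubes $\overline Q_L(x)$ which is good. Choose $\sigma$ to have the signs of the coordinates of $p'-p$. Then $u\ge a\ge\hat a(\xi)$ throughout $Q_L(x+3L\sigma)$, and \eqref{link} with $u_1=u_2=u$ gives
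\[
u(\xi)\ge\kappa\hat a(\xi)-k .
\]
This inequality holds either at $y$ or on the whole boundary of the bad component containing $y$. In both cases \eqref{minp} yields $0=u(y)\ge\kappa\hat a(y)-k-\frac12k\Rs^2$.
\end{proof}

\begin{prop}[ABP inequality]\label{abp}
Almost surely, the following holds for all sufficiently large $R$. Let $u\in\Sup(k\mathbf 1_E)$ be continuous in $B_{2R}$, and let $\Ks\subseteq B_R$. Let $P$ be a measurable set such that, for each $p\in P$, the function $u(y)-p\cdot y$ attains its minimum over $B_{2R}$ at a point of $\Ks$. Then
\begin{equation}\label{abpe}
|P|\le Ck^dR^{d/2}|\Ks+B_1|^{1/2}.
\end{equation}
Moreover, if $k$ is fixed and $E=E_R$ is negligible, then $|P|=o(R^d)$.
\end{prop}

\begin{proof}
By the Borel--Cantelli lemma, $\Rs_z\le R/2$ for all $|z|\le2R$ once $R$ is large. Lemma \ref{slopes} then gives
\[
|P|\le Ck^d\sum\Rs_z^{2d},
\]
where the sum runs over those $z$ for which $z+[0,1]^d$ meets $\Ks$ and $B_{\Rs_z}(z)$ meets $E$. There are at most $C|\Ks+B_1|$ terms. By the ergodic theorem, $\sum_{|z|\le2R}\Rs_z^{4d}\le CR^d$ for large $R$, so \eqref{abpe} follows from the Cauchy--Schwarz inequality. If $E_R$ is negligible then, for each $m$, there are only $o(R^d)$ terms with $\Rs_z\le m$. The others add up to at most $Cm^{-2d}R^d$.
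\end{proof}

\section{Homogenization with islands of ellipticity}\label{HO}

We assume (F1)--(F4) and prove Theorem \ref{T1} in three steps. The first two follow the scheme of \cite{CSW,AS1}. Here, however, the H\"older estimate comes last, and is deduced from homogenization.

\subsection*{Step one: The effective operator}
Given $M\in\Sy$ and $\alpha\in\R$, put $G(N,y):=F(M+N,y)-\alpha$ and let $k$ be a deterministic bound for $|G(0,\cdot)|$. Lemma \ref{diff} holds for $G$, as we see by adding a quadratic to both functions. For a ball $V$, let $v_V$ and $w_V$ vanish on $\partial V$ and solve
\[
G(D^2v_V,y)=0,\qquad\min\{G(D^2w_V,y),w_V\}=0\qquad\text{in }V.
\]
They exist and are continuous, by comparison and Perron's method, and $w_V$ is the least nonnegative supersolution. Thus $v_V\le w_V$, and $w_V$ increases with $V$ and with $\alpha$. Let $\Cs(V):=\{y\in V:w_V(y)=0\}$. For $V=B_R$ we have
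\begin{equation}\label{wbd}
0\le w_V\le\tfrac k2(R^2-|y|^2).
\end{equation}
We also have, in $V$,
\begin{equation}\label{three}
w_V\in\Sup(k),\qquad-w_V\in\Sup(k),\qquad v_V-w_V\in\Sup(k\mathbf 1_{\Cs(V)}).
\end{equation}
The first of these follows from Lemma \ref{diff}, and so do the other two away from $\Cs(V)$. At a point of $\Cs(V)$, the function $-w_V$ has a maximum, and any function touching $v_V-w_V$ from below also touches $v_V\in\Sup(k)$. The last two functions in \eqref{three} are nonpositive, so they stay in the same classes when extended by zero outside $V$.

Let $\Cs_\infty$ be the set of points $y$ which belong to $\Cs(V)$ for every ball $V\ni y$. This is a stationary closed set, so it is either almost surely empty or almost surely nonempty. It equals $\R^d$ if $\alpha\le\inf F(M,\cdot)$ and is empty if $\alpha>\sup F(M,\cdot)$. We define
\[
\overline F(M):=\sup\{\alpha:\Cs_\infty\ne\varnothing\text{ almost surely}\}.
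\]
This construction is monotone in the operator and commutes with adding constants. Hence $\overline F$ inherits (F2).

\subsection*{Step two: Correctors and effective ellipticity}

\begin{prop}\label{corr}
For each $M$, with $\alpha=\overline F(M)$, we have $\sup|v_{B_R}|=o(R^2)$ almost surely.
\end{prop}

\begin{proof}
By Lemma \ref{diff} and \eqref{minp}, changing $\alpha$ by $\eta$ changes $v_{B_R}$ by at most $|\eta|R^2/2$. Since $v_V\le w_V$ and $w_V\ge0$, it suffices to prove that
\[
\sup(w_{B_R}-v_{B_R})=o(R^2)\ \text{ if }\alpha>\overline F(M),\qquad\sup w_{B_R}=o(R^2)\ \text{ if }\alpha<\overline F(M).
\]
Let $u$ be $v_{B_R}-w_{B_R}$ in the first case and $-w_{B_R}$ in the second, extended by zero. Suppose that $\min u\le-\theta R^2$ along a sequence $R\to\infty$, where $\theta>0$. For each $p\in P:=B_{\theta R/6}$, the function $u(y)-p\cdot y$ attains its minimum over $\overline B_{2R}$ at a point where $u\le-\theta R^2/2$. Let $\Ks_R\subseteq B_R$ be the set of these points. Since $|P|=c\theta^dR^d$, we contradict Proposition \ref{abp} if we show that $\Cs(B_R)$ is negligible in the first case and that $\Ks_R$ is negligible in the second.

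In the first case $\Cs_\infty$ is empty. By compactness, the probability $\pi_m$ that $\Cs(B_m)$ meets $\overline B_1$ tends to zero as $m\to\infty$. If $x\in B_{R-m}$ lies in $\Cs(B_R)+B_1$, then $\Cs(B_m(x))$ meets $\overline B_1(x)$. By the ergodic theorem such points have upper density at most $\pi_m$, as required.

In the second case $\Cs_\infty$ is nonempty. Call $x$ \emph{typical} if $Q_L(x)$ is $\kappa$-linked and meets $\Cs_\infty$. Let $\eta>0$. By Lemma \ref{linked} and the ergodic theorem, applied separately to $\Pi$ and to $F$, we can choose $L\ge1$ and $\kappa$ so that the points which are not typical have upper density at most $\eta$. It remains to see that, for large $R$, no typical $x$ lies within distance $1$ of a point $y\in\Ks_R$.

Suppose that one does. By \eqref{wbd}, the distance from $y$ to $\partial B_R$ is at least a fixed multiple of $R$, so $Q_{\beta L}(x)\subseteq B_R$. Let $a$ be the affine function, with slope in $P$, which touches $u$ from below at $y$. The functions $u_1:=w_{B_R}$ and $u_2:=u-a$ are nonnegative, belong to $\Sup(k)$, and each vanishes somewhere in $Q_L(x)$. Their sum is $-a$, which is at least $\theta R^2/4$ in $Q_L(x)$. For large $R$ this violates \eqref{link}.
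\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}\textup{(i)}]
We apply Lemma \ref{ptf}, using $\phi^\varepsilon(x):=\varepsilon^2v_{B_{r/\varepsilon}}(x/\varepsilon)$ on the ball $B_r$. Only the lower ellipticity bound remains.

Let $0\ne N\ge0$ and $\eta:=\overline F(M)-\overline F(M+N)\ge0$. Let $v$ and $v'$ be the correctors in $B_{2R}$ for $M$ and $M+N$. For $s>0$, Lemma \ref{diff} shows that
\[
u:=\tfrac12y\cdot(N+sI)y+v'-v\in\Sup(\eta+d\Lambda s).
\]
By Proposition \ref{corr}, if $R$ is large and $p\in(N+sI)B_{R/2}$, then $u-p\cdot y$ attains its minimum in $B_R$. Therefore \eqref{abpe} gives
\[
|N|s^{d-1}\le\det(N+sI)\le C(\eta+d\Lambda s)^d.
\]
Taking $s$ to be a small multiple of $|N|$, we obtain $\eta\ge c|N|$.
\end{proof}

\subsection*{Step three: The H\"older estimate}
The covering argument below is an adaptation of those of Savin \cite{Sa} and of \cite{AS1}.

\begin{lem}\label{meas}
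There are $C_1\ge1$ and $c_1>0$ such that, almost surely, the following holds for all sufficiently large $r$. If $u\in\Sup(r^{-2})$ is continuous and nonnegative in $B_{8r}$ and $\min_{\overline B_r}u\le1$, then
\[
\bigl|(\{u\le C_1\}\cap B_{r/2})+B_1\bigr|\ge c_1r^d.
\]
\end{lem}

\begin{proof}
Set $a(y):=\min\{1,\dist(y,\R^d\setminus\I)\}$ and
\[
F_*(M,y):=\max_{0\le A\le2\Lambda I,\ \tr A\ge1}\bigl(-\tr(AM)\bigr)-a(y)^2\tr M .
\]
Then $2\M\le F_*$, and $F_*$ satisfies (F1)--(F4) with constant $2\Lambda+1$ and balls of radius $3$. By part (i) of the theorem, $\overline{F_*}$ is uniformly elliptic, and $\overline{F_*}(0)=0$. Comparison with a radial barrier gives $C_2$ with the following property: a nonnegative supersolution of $\overline{F_*}(D^2u)\ge-2$ in $B_8$ which is at least $C_2$ in $B_{1/4}$ exceeds $1$ on $\overline B_1$.

It follows that, for all large $r$, every $u$ as in the lemma has $\inf_{B_{r/4}}u<C_2$. Otherwise Lemma \ref{ptf}, applied to $\min\{u(r\,\cdot),C_2\}$ along a sequence $r\to\infty$, would contradict the choice of $C_2$.

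Let $T:=16(C_2+1)$ and $|p|\le1/(3r)$. At a minimum point of $u(y)+T|y|^2/r^2-p\cdot y$ in $\overline B_{2r}$, we have
\[
u(y)+T|y|^2/r^2\le C_2+T/16+1=T/8.
\]
Thus $y\in B_{r/2}$ and $u(y)\le C_1:=T/8$. Since $u+T|y|^2/r^2\in\Sup(Cr^{-2})$, the lemma follows from \eqref{abpe}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}\textup{(ii)}]
Call $x$ \emph{regular} if $Q_L(x)$ is $\kappa$-linked and the conclusion of Lemma \ref{meas}, centered at $x$, holds for all $r\ge L$. Fix $L\ge4$ and $\kappa$ so that the origin is regular with probability at least $\frac45$. For large $R$, at least three quarters of $B:=B_{R/20}$ consists of regular points.

Suppose that $0\le u\le1$ and $\pm u\in\Sup(hR^{-2})$ in $B_R$, with $\inf_Bu<h$ and $\sup_Bu>1-h$. We claim that $h\ge h_0$ for a deterministic $h_0>0$. Put
\[
E_j:=\{u\le C_1^jh\}\cap\overline B_{R/2},
\]
and let $D_j$ be the set of regular $x\in B$ with $r(x):=\dist(x,E_j)\ge L$. For $x\in D_j$ we have $r(x)\le R/10$, so Lemma \ref{meas} applies to $u/(C_1^jh)$ in $B_{8r(x)}(x)$. It shows that $B_{r(x)}(x)$ contains a subset of $(E_{j+1}+B_1)\setminus(E_j+B_1)$ of measure at least $c_1r(x)^d$. By the Vitali covering lemma,
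\[
|E_{j+1}+B_1|\ge|E_j+B_1|+c|D_j|.
\]
The sets $D_j$ decrease, so $|D_J|\le|B|/4$ for a deterministic $J$. The same is true for $1-u$ in place of $u$. Hence there is a regular $x$ such that both $u$ and $1-u$ are at most $C_1^Jh$ somewhere in $Q_L(x)$. Now \eqref{link} gives $C_1^Jh\ge\kappa/2-h$, and the claim follows.

After normalizing $u$, we conclude that, for all large $R$ and all continuous $u$ with $\pm u\in\Sup(k)$ in $B_R$,
\[
\osc_{B_{R/20}}u\le\Bigl(1-\frac{h_0}2\Bigr)\osc_{B_R}u+\frac2{h_0}kR^2 .
\]
Iterating this inequality and recalling Lemma \ref{diff} completes the proof.
\end{proof}

\section{Homogenization without ellipticity}\label{NO}

We now assume (F5) instead of (F4). Replacing $F$ by $F(M+\cdot,\cdot)$, we may take $M=0$ in \eqref{cell}. Constants depend only on $d,\Lambda$ and $K$.

\subsection*{Step one: The effect of a source}
Fix a smooth function $0\le\chi\le1$ which equals $1$ on $\overline B_K$ and vanishes outside $B_{K+1}$. For a finitely supported $\xi:\Z^d\to\R$, let $v(\cdot;\omega,\xi)$ be the bounded solution of
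\[
R^{-2}v+F(D^2v,y,\omega)=\sum_z\xi_z\chi(y-z)\qquad\text{in }\R^d.
\]
Existence and comparison for bounded solutions are standard \cite{CIL}. Comparing $v_R=v(\cdot;\omega,0)$ with constants and with its translates, we find that
\begin{equation}\label{lip}
|v_R|\le KR^2\qquad\text{and}\qquad|v_R(y)-v_R(y')|\le KR^2|y-y'|.
\end{equation}
Comparison also shows that $v$ is nondecreasing in each $\xi_z$ and that
\begin{equation}\label{sup}
|v(\cdot;\omega,\xi)-v(\cdot;\omega,\xi')|\le CR^2\max_z|\xi_z-\xi'_z|.
\end{equation}
If $\omega$ and $\omega'$ differ only at the site $z$, then the two operators differ by at most $K\chi(\cdot-z)$. Writing $e_z$ for the indicator of $z$, we obtain
\begin{equation}\label{dom}
v(\cdot;\omega,\xi-Ke_z)\le v(\cdot;\omega',\xi)\le v(\cdot;\omega,\xi+Ke_z).
\end{equation}
The next lemma is where the lower bound on the trace is used.

\begin{lem}\label{bump}
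For $1\le\ell\le R$, we have
\begin{align}
|v(0;\omega,\xi)-v(0;\omega,\xi')|&\le CR\sum_ze^{-c|z|/R}|\xi_z-\xi'_z|,\label{one}\\
|v(0;\omega,\xi)-v(0;\omega,0)|&\le\frac{CR^2}\ell\sup_{y\in\R^d}\sum_ze^{-|y-z|/\ell}|\xi_z|.\label{sparse}
\end{align}
Moreover, changing all the $\omega_z$ with $|z|>R^2$ changes $v_R(0)$ by at most $C$.
\end{lem}

\begin{proof}
Let $\langle y\rangle:=(1+|y|^2)^{1/2}$ and $b_\ell:=\ell e^{-\langle y\rangle/\ell}$ for $\ell\ge1$. Since $D^2\langle y\rangle\ge\langle y\rangle^{-3}I$, we have
\[
D^2b_\ell\le e^{-\langle y\rangle/\ell}\bigl(\ell^{-1}-\langle y\rangle^{-3}\bigr)I.
\]
If $b:=\sum_zt_zb_\ell(\cdot-z)$ with bounded $t_z\ge0$, then (F2) gives, for every $N$,
\[
F(N+D^2b,y)-F(N,y)\ge c\sum_zt_z\chi(y-z)-d\Lambda\ell^{-2}b .
\]
With $\ell=\sqrt{d\Lambda}\,R$, the last term is cancelled by the zeroth-order term $R^{-2}b$. Taking $t_z=C|\xi_z-\xi_z'|$, we see that $v(\cdot;\omega,\xi')+b$ is a supersolution of the equation for $\xi$. This gives \eqref{one}. The choice $t_z=CK\mathbf 1_{\{|z|>R^2\}}$ gives the final assertion. For $\ell\le R$ we add the constant $d\Lambda R^2\ell^{-2}\sup b$ to the supersolution, and obtain \eqref{sparse}.
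\end{proof}

\subsection*{Step two: Concentration}

\begin{prop}\label{conc}
There is a deterministic number $\mu_R$ such that, for all $t\ge0$,
\[
\PP\bigl[\,|R^{-2}v_R(0)+\mu_R|>tR^{-1/(d+2)}\bigr]\le CR^{2d}e^{-ct}.
\]
\end{prop}

\begin{proof}
Let $D:=\Z^d\cap\overline B_{R^2}$. By Lemma \ref{bump}, we may freeze the $\omega_z$ with $z\notin D$ at fixed values. Set
\[
\ell:=R^{1/(d+2)},\qquad\delta:=\ell^{-d}.
\]
For $z\in D$, let $\eta_z$ be Bernoulli with mean $\delta$ and let $\zeta_z$ have density $\frac12e^{-|t|}$, all independent of each other and of $\omega$. Put $\xi_z:=\eta_z\zeta_z$ for $z\in D$, $\xi_z:=0$ otherwise, and
\[
X:=v(0;\omega,\xi).
\]

\emph{The noise has little effect.} For $0\le s\le1$ we have $\E[e^{s|\xi_z|/2}]\le1+\delta s$. Hence $S(y):=\sum_ze^{-|y-z|/\ell}|\xi_z|$ satisfies
\[
\E[e^{S(y)/2}]\le\exp(C\delta\ell^d)\le C.
\]
Also $\sup_{\R^d}S\le C\max_DS$, since $S$ does not decrease under projection onto $\overline B_{R^2}$ and changes by a bounded factor over bounded distances. So \eqref{sparse} gives
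\begin{equation}\label{close}
\PP\bigl[\,|X-v_R(0)|>tR^2/\ell\,\bigr]\le CR^{2d}e^{-ct}.
\end{equation}

\emph{The gradient in the noise is small.} For fixed $\omega$ and $\eta$, the variable $X$ is a nondecreasing Lipschitz function of $\zeta\in\R^D$. At a point of differentiability, each partial derivative lies in $[0,CR]$ by \eqref{one}. Their sum is the derivative in the direction $(1,\dots,1)$, which is at most $CR^2$ by \eqref{sup}. Thus, almost surely,
\begin{equation}\label{grad}
\sum_{z\in D}(\partial_{\zeta_z}X)^2\le CR^3 .
\end{equation}

\emph{This gradient controls the dependence on $\omega$.} Let $Y:=e^{\theta X/2}$ with $|\theta|\le c/R$, which is square integrable by \eqref{one}. The Efron--Stein inequality \cite[Theorem 3.1]{BLM} states that
\[
\Var Y\le\sum_{z\in D}\E[\Var_zY],
\]
where $\Var_z$, and $\E_z$ below, act on $(\omega_z,\eta_z,\zeta_z)$ only. Fix the other variables and write $Y=g(\omega_z,\xi_z)$. The function $g$ is monotone in its second argument. Hence \eqref{dom} gives, for an independent copy $\omega_z'$ of $\omega_z$,
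\[
|g(\omega_z,0)-g(\omega'_z,0)|\le\int_{-K}^K|\partial_tg(\omega_z,t)|\,dt .
\]
Hardy's inequality for the exponential measure reads
\[
\int_\R\bigl(g(\omega_z,t)-g(\omega_z,0)\bigr)^2e^{-|t|}\,dt\le4\int_\R\partial_tg(\omega_z,t)^2e^{-|t|}\,dt .
\]
Since $\Var_zY$ is at most the mean of $(g(\omega_z,\xi_z)-g(\omega_z',0))^2$, these two inequalities yield
\[
\Var_zY\le C\,\E_z\int_\R\partial_tg(\omega_z,t)^2e^{-|t|}\,dt=\frac{2C}\delta\,\E_z\bigl[(\partial_{\zeta_z}Y)^2\bigr].
\]
We sum over $z$ and use \eqref{grad}. As $R^3/\delta=R^4/\ell^2$, we obtain
\[
\Var\bigl(e^{\theta X/2}\bigr)\le\theta^2s^2\,\E\bigl[e^{\theta X}\bigr],\qquad s:=CR^2/\ell .
\]

The rest is the usual passage from a Poincar\'e inequality to exponential tails (see \cite[Section 3.6]{BLM}). The function $\psi(\theta):=\E[e^{\theta(X-\E X)}]$ satisfies $\psi(\theta)\le(1-\theta^2s^2)^{-1}\psi(\theta/2)^2$. Iterating, and using $\psi(2^{-n}\theta)^{2^n}\to1$, we get $\psi(\theta)\le C$ for $|\theta|\le c/s$. Thus $\PP[|X-\E X|>tR^2/\ell]\le Ce^{-ct}$. In view of \eqref{close}, the proposition holds with $\mu_R:=-R^{-2}\E X$.
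\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By stationarity, Proposition \ref{conc} holds at every point of $\R^d$, with the same $\mu_R$. We apply it on a grid of mesh $1/R$ and use \eqref{lip}. This gives \eqref{rate} with $\mu_R$ in place of $\overline F(0)$.

Let $R\le R'\le2R$ and $\eta_R:=CR^{-1/(d+2)}\log R$. With positive probability, we have
\[
|F(D^2v_R,y)-\mu_R|\le\eta_R\quad\text{and}\quad|F(D^2v_{R'},y)-\mu_{R'}|\le\eta_R\qquad\text{in }B_{R^2}.
\]
Suppose that $\tau:=\mu_{R'}-\mu_R-2\eta_R$ is positive. Then $v_R+\tau(R^4-|y|^2)/(2d\Lambda)$ is a subsolution of $F\le\mu_{R'}-\eta_R$ in this ball. Comparing it with $v_{R'}$ and using \eqref{lip}, we find that $\tau R^4\le CR^2$. The roles of $R$ and $R'$ may be exchanged, so $|\mu_R-\mu_{R'}|\le C\eta_R$. Summing over dyadic scales shows that $\mu_R$ has a limit $\overline F(0)$, with $|\mu_R-\overline F(0)|\le C\eta_R$. This proves \eqref{rate}.

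The operator $\overline F$ inherits (F2) by comparison in \eqref{cell}. By \eqref{lip}, \eqref{rate} and the Borel--Cantelli lemma, the functions $\phi^\varepsilon(x):=\varepsilon^2v_R(x/\varepsilon)$, with $R:=\lceil\varepsilon^{-1/2}\rceil$, satisfy the hypothesis of Lemma \ref{ptf}.
\end{proof}

\subsection*{Step three: Dependence on the gradient}

\begin{proof}[Proof of Theorem \ref{T3}]
For $\theta=(M,p,s)\in\Sy\times\mathcal P\times\R$, the operator
\[
G_\theta(N,y):=s\,m(y)+F(M+N,p,y)
\]
satisfies the hypotheses of Theorem \ref{T2}, locally uniformly in $\theta$. Let $v_{\theta,R}$ solve $R^{-2}v+G_\theta(D^2v,y)=0$, and let $\overline G(\theta)$ be the limit of $-R^{-2}v_{\theta,R}(0)$.

To compare $v_{\theta,R}$ and $v_{\theta',R}$, we double the variables with the penalty $\frac12R^3|y-z|^2$. At an approximate maximum, $|y-z|\le C/R$ by \eqref{lip}, and the matrices in \eqref{sums} satisfy $X\le Y$ and $|X|,|Y|\le3R^3$. Therefore
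\[
R^{-2}\sup|v_{\theta,R}-v_{\theta',R}|\le C\bigl(R^{-1}+R^3|\theta-\theta'|\bigr).
\]
By \eqref{rate}, it follows that $\overline G$ is continuous. By comparison, it is nonincreasing in $M$, increases in $s$ at a rate between $1$ and $\Lambda$, and lies between the infimum and the supremum of $G_\theta(0,\cdot)$. The relation
\[
\overline G\bigl(M,p,-\overline H(M,p)\bigr)=0
\]
thus defines a continuous, degenerate elliptic $\overline H$, which is bounded on bounded sets. In the singular case, $|\overline H(M,p)|\le C(|M|+|p|)$ for $|p|\le1$. For such operators, bounded subsolutions and supersolutions of $u_t+\overline H(D^2u,Du)=0$ which attain the same uniformly continuous initial data uniformly are ordered \cite[Theorem 2.1]{GGIS}.

Comparison with $u_1\pm Ct$, for smooth approximations $u_1$ of $u_0$, shows that the half-relaxed limits of $u^\varepsilon$ are bounded and attain the data $u_0$ uniformly. It remains to prove that the upper limit $\overline u$ is a subsolution, the lower limit being similar. By \eqref{rate} and the Borel--Cantelli lemma, almost surely, for each compact set of parameters and all large integers $R$,
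\begin{equation}\label{net}
\sup_{B_{R^9}}\bigl|R^{-2}v_{\theta,R}+\overline G(\theta)\bigr|\le R^{-1/(d+3)}
\end{equation}
for every $\theta$ in that set with coordinates in $R^{-4}\Z$.

Let $\varphi$ be smooth, and let $\overline u-\varphi$ have a strict local maximum at $(x_0,t_0)$, where $D\varphi\in\mathcal P$. Along a subsequence, $u^\varepsilon-\varphi$ attains its maximum over a fixed neighborhood at points $(x_\varepsilon,t_\varepsilon)\to(x_0,t_0)$. Let $R:=\lceil\varepsilon^{-1/8}\rceil$. Let $\theta$ be a grid point within $CR^{-4}$ of $(D^2\varphi,D\varphi,\varphi_t)(x_\varepsilon,t_\varepsilon)$, and set $\psi:=\varphi+|x-x_\varepsilon|^4+|t-t_\varepsilon|^4$. We maximize
\[
u^\varepsilon(x,t)-\psi(x,t)-\varepsilon^2v_{\theta,R}(y)-\tfrac12\varepsilon^2R^3|x/\varepsilon-y|^2 .
\]
By \eqref{lip}, at a maximum point,
\[
|x-x_\varepsilon|+|t-t_\varepsilon|\le C(\varepsilon R)^{1/2}\le CR^{-7/2}\qquad\text{and}\qquad|x/\varepsilon-y|\le C/R.
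\]
In particular $y\in B_{R^9}$, and $q:=\varepsilon R^3(x/\varepsilon-y)$ satisfies $|q|\le CR^{-6}$. The theorem on sums gives $X\le Y$, of norm at most $CR^3$, such that
\[
m(x/\varepsilon)\psi_t+F(D^2\psi+X,D\psi+q,x/\varepsilon)\le0\le R^{-2}v_{\theta,R}(y)+G_\theta(Y,y).
\]
The left side differs from $G_\theta(X,y)$ by at most $C(R^{-1}+R^3R^{-7/2})$, and $G_\theta(Y,y)\le G_\theta(X,y)$. Hence \eqref{net} gives $\overline G(\theta)\le o(1)$. In the limit, $\varphi_t+\overline H(D^2\varphi,D\varphi)\le0$ at $(x_0,t_0)$.

In the singular case we must also consider $D\varphi(x_0,t_0)=0$. If $D^2\varphi(x_0,t_0)=0$ as well, then the inequality at $(x_\varepsilon,t_\varepsilon)$ gives $\varphi_t(x_0,t_0)\le0$ directly, since $|F|\le C(|M|+|p|)$. The general case reduces to the two already treated, by the device of Barles and Georgelin \cite{BG}. Maximize $\overline u(x,t)-\varphi(z,t)-j|x-z|^4$. If $x\ne z$ at the maximum, then a translate of $\varphi$ is a test function with nonzero gradient. If $x=z$, then $D^2\varphi(z,t)\ge0$, and the test function $\varphi(z,\cdot)+j|\cdot-z|^4$ shows that $\varphi_t(z,t)\le0$. Either way, sending $j\to\infty$ gives $\varphi_t+\overline H_*(D^2\varphi,0)\le0$ at $(x_0,t_0)$, where $\overline H_*$ is the lower envelope.
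\end{proof}

\section{Failure of homogenization under weaker hypotheses}\label{CE}

Let $a$ and $f$ be smooth, $\Z^d$-periodic functions. Suppose that $a=0$ on the hyperplanes $\{y_2\in\frac12\Z\}$, that $f=0$ on $\{y_2\in\Z\}$ and that $f=1$ on $\{y_2\in\frac12+\Z\}$. After a uniformly distributed translation, the operator
\[
F(M,y):=-M_{11}-a(y)^2\tr M-f(y)
\]
satisfies (F1)--(F3). Take $U=B_1$ and $g=0$ in \eqref{bvp}.

The restriction of $u^\varepsilon$ to each of the rescaled hyperplanes solves $-u_{x_1x_1}=f$. To see this, add $j$ times the squared distance to the hyperplane to a test function. This penalty tends to zero at the contact points as $j\to\infty$, and hence so does $ja^2$. By comparison, $u^\varepsilon=0$ on one family of hyperplanes and $u^\varepsilon=\frac12(1-|x|^2)$ on the other. Both families become dense as $\varepsilon\to0$, so $u^\varepsilon$ has no uniform limit.

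We may choose $a=1$ on a periodic array of balls, or even on a set of density arbitrarily close to $1$. Thus no condition on the volume fraction of the elliptic region can replace (F4). The choice $a\equiv0$ shows that ergodicity cannot replace independence in (F5).

Finally, the lower bound on the trace cannot simply be dropped. In the example of \cite[Section 5]{AS1}, the equation is uniformly elliptic outside a Poisson family of balls and has a finite range of dependence. Inside these balls a controller can make the trace small, and the solutions diverge as $\varepsilon\to0$.

\end{document}
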